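\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\T{\mathcal T}
\def\LL{\mathcal L}
\def\PP{\mathcal P}
\def\loc{\operatorname{loc}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Bicombings of free-by-cyclic groups]{Free-by-cyclic groups, hard splittings, and bicombings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping torus of every automorphism of a finitely generated free group is bicombable. It carries an equivariant family of paths, of linearly bounded length, that fellow-travel synchronously when either endpoint is moved. This includes the groups that are not CAT$(0)$, such as Gersten's. When the automorphism grows polynomially we construct more: an equivariant, coarsely Lipschitz barycentre for all finitely supported probability measures. Parts of the construction resemble the hard splittings and nibbled futures of Bridson and Groves.
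\end{abstract}

\maketitle

Much of what is known about the groups $F\rtimes_\phi\Z$, with $F$ free of finite rank, was suggested by the geometry of surface bundles. If $\phi$ is induced by a homeomorphism of a compact surface, the mapping torus is automatic \cite{Ep}. If $\phi$ has no periodic conjugacy class, it is hyperbolic \cite{Brink}. It is natural to look for a form of non-positive curvature shared by the whole class, but the usual candidates fail. Gersten \cite{Ge2} showed that the mapping torus of
\[ a\mapsto a,\qquad b\mapsto ba,\qquad c\mapsto ca^2 \]
does not embed in any CAT$(0)$ group. Munro and Petyt \cite{MP} showed that many free-by-cyclic groups have no coarse median, and non-automatic examples were announced by Brady, Bridson and Reeves (see the introduction of \cite{BG}). What survives is the quadratic isoperimetric inequality. This was proved by Macura \cite{Mac} for polynomially growing $\phi$, and in general by Bridson and Groves \cite{BG}, through a long analysis of cancellation in van Kampen diagrams.

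The usual reason for a group to satisfy such an inequality is that it has a combing. A group is {\em combable} if one can choose a path from $1$ to each element so that paths to adjacent elements stay uniformly close at equal times. It is {\em bicombable} if the translates of these paths also stay close when the initial point is moved \cite{Sh}. Free-by-cyclic groups have long been known to admit {\em asynchronous} combings \cite{Br}, but the paths involved can be very long, and they stay close only after reparameterisation. Bicombings are known for the CAT$(0)$ examples (see \cite{Ly}) and for the hierarchically hyperbolic ones, which were characterised in \cite{BGGH} and are semihyperbolic by \cite{HHP}. To our knowledge it has remained open whether every free-by-cyclic group is combable, even for Gersten's example and with no restriction on the length of the paths. Our purpose here is to settle this problem, and the corresponding one for bicombings.

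Let $G$ be a group with a word metric $d$. A {\em Lipschitz bicombing} of $G$ is a map $\sigma:G\times G\times[0,1]\to G$ such that
\[ \sigma(x,y,0)=x,\qquad \sigma(x,y,1)=y,\qquad \sigma(gx,gy,u)=g\,\sigma(x,y,u), \]
and such that, for some constant $C$,
\[ d\big(\sigma(x,y,u),\sigma(x',y',u')\big)\le C\big(d(x,x')+d(y,y')+|u-u'|\,d(x,y)+1\big). \]
Our main result is the following.

\medskip
\noindent{\bf Bicombing Theorem:} {\em For every finitely generated free group $F$ and every $\phi\in{\rm Aut}(F)$, the group $F\rtimes_\phi\Z$ has a Lipschitz bicombing. In particular, it is bicombable by paths of linearly bounded length.}
\medskip

There is no need to replace $\phi$ by a power. We do not claim that the paths are uniform quasi-geodesics, which is the further condition in the definition of a semihyperbolic group \cite{AB}, and which some authors include in the word ``combing''. Whether that can also be arranged is left open.

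Parts of the proof resemble the beaded decomposition of Bridson and Groves \cite{Beads}. They cut a path at {\em hard splittings}, which survive every tightening of its iterated images and persist in subpaths. They then follow its {\em nibbled futures}, in which the path is repeatedly mapped forward and trimmed at the ends. Among the units that persist are the growing exceptional paths, whose length changes at a constant rate. Such a path is shortest at one moment, and a short route through the mapping torus ought to cross it at about that height. We call this height a {\em pin}. The difficulty is that moving an endpoint by a single step nibbles the path, and may create or destroy a distant pin. We therefore let each pin take effect gradually as the endpoint recedes from it. The pins that are only partly in effect then lie at geometrically increasing distances, and so their influence can be summed. Our argument is geometric, and invokes neither the main theorem of \cite{Beads} nor the quadratic inequality.

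In the presence of both endpoints it is easier to average measures than to join points, so for polynomially growing $\phi$ we construct a barycentre map (Theorem \ref{Bary}). The link between barycentres and bicombings is familiar for contracting maps \cite{St,De,Ba}. Here Lipschitz constants may deteriorate from one stratum to the next, provided that they do not accumulate along a path.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Hard splittings and trees of spaces}\label{s:split}

In this section we extract from the train-track technology the one fact that we need, and build the spaces in which we shall work.

We write $A\lesssim B$ if $A\le CB$ for a constant $C$ that is independent of the points, lines and measures under discussion, and $A\asymp B$ if also $B\lesssim A$. A map $f$ is {\em coarsely Lipschitz} if $d(fx,fy)\lesssim d(x,y)+1$. A graph is identified with its vertex set, with the path metric.

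\subsection{Polynomial groups}
An automorphism of $F$ is {\em polynomially growing} if the length of every conjugacy class grows at most polynomially under iteration. A {\em polynomial group} is a group $G$ with a non-zero homomorphism $t:G\to\Z$ whose kernel $F$ is free of finite rank (possibly zero), such that $G$ acts on $F$ by polynomially growing automorphisms. We call $t$ the {\em height} and the rank of $F$ the {\em rank}. Such a group is torsion-free.

The following proposition is well known (cf.\ \cite{Mac}). It expresses the fact that edges of a highest parabolic stratum are never cancelled, which is the source of the hard splittings into basic paths in \cite{Beads}. We include the proof because it is usually stated for a power of $\phi$.

\begin{proposition}\label{Tree}
A polynomial group $G$ of positive rank acts without inversions on a simplicial tree $\T$, with at least one edge and finitely many orbits of edges, so that
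\begin{enumerate}
\item $t$ is injective and non-zero on each edge stabiliser; and
\item each vertex stabiliser $G_v$, with the restriction of $t$, is a polynomial group of smaller rank.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $G=F\rtimes_\phi\Z$ and let $f:\Gamma\to\Gamma$ be a relative train track map for $\phi$ \cite[Theorem 5.12]{BH}. It has no exponential stratum, since such a stratum forces some conjugacy class to grow exponentially \cite{BH,BFH}. Replace $\Gamma$ by the component carrying $F$ in the lowest filtration element that has such a component. Let $H$ be the top stratum, and let $\Gamma'$ consist of the lower strata and all the vertices. No component of $\Gamma'$ carries $F$, so $H$ is not a zero stratum. Thus its transition matrix is a permutation matrix.

Obtain $\T$ from the universal cover of $\Gamma$ by collapsing each component of the preimage of $\Gamma'$. The group $F$ acts freely on the edges of $\T$. The lift of $f$ corresponding to $\phi$ induces a $\phi$-equivariant simplicial self-map of $\T$ that permutes the $F$-orbits of edges. This map is therefore bijective on edges, and so it is an automorphism. Hence $G$ acts on $\T$, and we subdivide to remove inversions.

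There are finitely many $F$-orbits of edges and of vertices, so $t$ is non-zero on every stabiliser. This gives (1). Each $F\cap G_v$ is a proper free factor of $F$, on which $G_v$ acts by restrictions of polynomially growing automorphisms. This gives (2).
\end{proof}

\subsection{Models and lines}
A {\em model} for a polynomial group $G$ is a connected graph $Y$ on which $G$ acts freely, with finitely many orbits of vertices and edges, together with a $1$-Lipschitz function $t:Y\to\Z$ satisfying $t(gy)=t(g)+t(y)$. A subdivided Cayley graph is an example. Any model is equivariantly quasi-isometric to $G$.

A {\em line} in $Y$ is a map $L:\Z\to Y$ such that $cL(s)=L(s+t(c))$ for all $s$, for some $c\in G$ of positive height. The group acts on lines by $(gL)(s)=g\,L(s-t(g))$. Since $t$ is injective on the stabiliser of a line, this stabiliser is infinite cyclic. A {\em system} is an invariant set of lines with finitely many orbits. The lines in a system are uniformly Lipschitz, and $|t(L(s))-s|$ is uniformly bounded.

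\subsection{The tree of spaces}\label{ss:X}
Let $G$ and $\T$ be as in Proposition \ref{Tree}. Take an equivariant family of disjoint models for the groups $G_v$, with heights satisfying $t(gy)=t(g)+t(y)$ for all $g\in G$. For each edge $e$ of $\T$ take a further bi-infinite path $L_e$, whose vertex $L_e(s)$ has height $s$, and put $gL_e(s)=L_{ge}(s+t(g))$. By Proposition \ref{Tree}(1) this action is free. Equivariantly join each $L_e(s)$ by an edge to a vertex of height $s$ in each of the two models at the ends of $e$.

The resulting graph $X$ is a model for $G$. Let $Y_v\subset X$ consist of the model at $v$, the {\em edge lines} $L_e$ with $e$ incident at $v$, and the edges joining these lines to that model. Then $Y_v$ is a model for $G_v$.

Distinct edge lines are disjoint, and each of them separates $X$. A path that leaves $Y_v$ through $L_e$ must return through $L_e$. The excursion is at least as long as the corresponding segment of $L_e$, because $t$ is $1$-Lipschitz. Thus {\em $Y_v$ is isometrically embedded in $X$.}

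We give the edges of $\T$ length $1$ and also write $e$ for the midpoint of the edge $e$. The {\em nodes} of $\T$ are its vertices and midpoints. The {\em location} $\loc(z)$ of $z\in X$ is the node $e$ if $z\in L_e$, and otherwise it is the unique vertex $v$ with $z\in Y_v$. The locations of adjacent points are equal or are the two ends of a half-edge.

\section{Barycentres}

Here we introduce the structure that will be carried through the induction on rank.

Let $\PP(Y)$ be the set of finitely supported probability measures on a metric space $Y$. We identify a point with its Dirac mass. A finitely supported signed measure $\eta$ of total mass zero has the {\em Kantorovich norm}
\[ \norm{\eta}=\sup\Big\{\int f\,d\eta \ :\ f:Y\to\mathbb R \text{ is $1$-Lipschitz}\Big\}, \]
and we measure distances in $\PP(Y)$ by $\norm{\mu-\nu}$. Then $\norm{\mu-y}=\int d(w,y)\,d\mu(w)$. A $C$-Lipschitz map $Y\to\PP(Y')$ extends affinely to a $C$-Lipschitz map $\PP(Y)\to\PP(Y')$. The norm is unchanged if $Y$ is isometrically embedded in a larger space. In a model we write $t(\mu)=\int t\,d\mu$.

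\begin{definition}
A {\em barycentre} on a metric $G$-space $Y$ is an equivariant, coarsely Lipschitz map $\beta:\PP(Y)\to Y$ for which $d(\beta(y),y)$ is bounded as $y$ ranges over $Y$.
\end{definition}

Barycentres can be transported along equivariant quasi-isometries. So a polynomial group has a barycentre if and only if one, and hence each, of its models does.

\begin{lemma}\label{BaryComb}
If a finitely generated group has a barycentre, then it has a Lipschitz bicombing.
\end{lemma}

\begin{proof}
After a bounded change we may assume that $\beta(x)=x$ for every group element $x$. Put $\sigma(x,y,u)=\beta((1-u)x+uy)$. The measures associated to $(x,y,u)$ and $(x',y',u')$ are at distance at most $|u-u'|d(x,y)+d(x,x')+d(y,y')$.
\end{proof}

\begin{theorem}[Polynomial groups have barycentres]\label{Bary}
Every polynomial group has a barycentre.
\end{theorem}

The proof occupies Sections \ref{s:lines}--\ref{s:proof}.

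\section{A reduction to polynomial growth}

In this section we show that Theorem \ref{Bary} implies the Bicombing Theorem. We rely on the following result, which was announced by Gautero and Lustig.

\begin{theorem}[Ghosh \cite{Gh}, Dahmani--Li \cite{DL}]\label{RH}
The group $F\rtimes_\phi\Z$ is hyperbolic relative to a finite, possibly empty, family of subgroups, each of which is the mapping torus of a polynomially growing automorphism of a finitely generated free group.
\end{theorem}

Let $G$ be a finitely generated relatively hyperbolic group. Its peripheral subgroups are undistorted, and for each $r$ the $r$-neighbourhoods of distinct peripheral cosets have intersections of uniformly bounded diameter \cite{DS,Os}. Moreover there is a constant $\kappa$, and each geodesic $\gamma$ in the Cayley graph has a set of {\em transition vertices}, including its endpoints, with these properties.
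\begin{enumerate}
\item[(T1)] The segment of $\gamma$ between consecutive transition vertices is a single edge or lies in the $\kappa$-neighbourhood of a peripheral coset.
\item[(T2)] If corresponding endpoints of $\gamma$ and $\gamma'$ are at distance at most $1$, then their sets of transition vertices are at Hausdorff distance at most $\kappa$.
\end{enumerate}
Property (T1) is \cite[Lemma 8.10]{Hr}, and (T2) combines \cite[Proposition 8.13]{Hr} with \cite[Proposition 3.15]{Os}. The next argument is of a standard type.

\begin{proposition}\label{RHcomb}
If each peripheral subgroup has a Lipschitz bicombing, then so does $G$.
\end{proposition}

\begin{proof}
By translation, each peripheral coset $P$ has a bicombing $\sigma_P$. Given $x$ and $y$, take a geodesic $\gamma:[0,d(x,y)]\to G$ joining them, and define $\hat\gamma$ as follows. At transition times $\hat\gamma=\gamma$. Let $a<b$ be consecutive transition times and let $a<s<b$. If $b=a+1$, put $\hat\gamma(s)=\gamma(a)$. Otherwise take $P$ as in (T1) and $p,q\in P$ within $\kappa$ of $\gamma(a),\gamma(b)$, and put
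\[ \hat\gamma(s)=\sigma_P\Big(p,q,\frac{s-a}{b-a}\Big). \]
We make all choices for $x=1$ and translate them, and we set $\sigma(x,y,u)=\hat\gamma(u\,d(x,y))$.

Since $P$ is undistorted, $\hat\gamma$ is uniformly coarsely Lipschitz on each $[a,b]$. It agrees with $\gamma$ at transition times, so it is uniformly coarsely Lipschitz throughout. It remains to bound $d(\hat\gamma(s),\hat\gamma'(s))$ when corresponding endpoints of $\gamma$ and $\gamma'$ are at distance at most $1$. Here each path is taken to be constant after it ends.

By (T2), each transition time of either path is within $\kappa+1$ of a transition time of the other, at which the two points are within $\kappa$. This gives the bound when $s$ is within any fixed distance $M$ of a transition time of $\gamma$. Otherwise $s$ lies deep inside an interval $[a,b]$ as above. If $M$ is large, $s$ also lies between consecutive transition times $a',b'$ of $\gamma'$ with $|a-a'|,|b-b'|\le\kappa+1$. The cosets used for $[a,b]$ and $[a',b']$ both pass near $\gamma(a)$ and $\gamma(b)$, at a distance bounded independently of $M$. So they coincide if $M$ is large enough, and the inequality for $\sigma_P$ gives the required bound.
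\end{proof}

\section{The futures of vertical lines}\label{s:lines}

We now show that two lines either stay parallel or separate at a definite rate. The behaviour to keep in mind is that of a growing exceptional path.

\begin{example}
For Gersten's automorphism, $\phi^s(ba^{-k}c^{-1})=ba^{-k-s}c^{-1}$. The flow lines through the ends of this path are close at time $s=-k$, and they separate as $s$ moves away from $-k$ in either direction. By contrast, $ba^kb^{-1}$ is fixed by $\phi$, and the flow lines through its ends are parallel.
\end{example}

For lines $L,L'$ we write $\rho(s)=d(L(s),L'(s))$.

\begin{proposition}\label{Dichotomy}
Let $\LL$ be a system of lines in a model for a polynomial group. There is $N\ge1$ such that each $L\in\LL$ is stabilised by an element $c_L$ of height $N$, and such that whenever $c_L\ne c_{L'}$,
\begin{equation}\label{div}
|s-s'|\lesssim\rho(s)+\rho(s')+1\qquad\text{for all }s,s'\in\Z .
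\end{equation}
\end{proposition}

\begin{proof}
If the conclusion holds for $N$, it holds for every multiple of $N$. It is unaffected by a change of model. It is also unaffected if we replace an orbit representative $L$ by another line that is fixed by the stabiliser of $L$, since the two lines remain a bounded distance apart.

We induct on the rank. In rank zero all the $c_L$ are equal. In positive rank we work in the model $X$ of Subsection \ref{ss:X}. Call $L$ {\em elliptic} or {\em hyperbolic} according to the action of its stabiliser on $\T$. We may assume that each elliptic $L$ lies in a space $Y_v$, assigned equivariantly, with $v$ fixed by the stabiliser of $L$. The lines assigned to $v$ and the edge lines at $v$ form a system for $G_v$. Choose $N$ so that the proposition holds for all of these systems and so that every $c_L$ exists. Suppose that $c_L\neq c_{L'}$.

\smallskip
{\bf Case 1:} {\em $L\subset Y_v$ and $L'\subset Y_{v'}$ are elliptic.} Consider the sequence $L=L_0,L_1,\dots,L_{n+1}=L'$, where $L_1,\dots,L_n$ are the edge lines along $[v,v']$. Consecutive terms lie in a common vertex space, and $c_{L_j}\neq c_{L_{j+1}}$ for some $j$. A geodesic from $L(s)$ to $L'(s)$ meets both $L_j$ and $L_{j+1}$, at heights that differ from $s$ by $\lesssim\rho(s)+1$. Hence $d(L_j(s),L_{j+1}(s))\lesssim\rho(s)+1$ for every $s$. Vertex spaces are isometrically embedded, so \eqref{div} follows from the inductive hypothesis.

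\smallskip
{\bf Case 2:} {\em At least one of $L,L'$ is hyperbolic.} To each hyperbolic line assign, equivariantly, a parameterisation $A:\mathbb R\to\T$ of the axis of $c_L$ with constant speed $\alpha>0$, such that $c_LA(s)=A(s+N)$. For an elliptic line let $A$ be constant at the assigned vertex, and let $\alpha=0$. Only finitely many speeds occur, and $A(s)$ is uniformly close to $\loc L(s)$. Let $A,A'$ and $\alpha,\alpha'$ be the data for $L,L'$. Then
\[ r:=\max\{d(A(s),A'(s)),\,d(A(s'),A'(s'))\}\lesssim\rho(s)+\rho(s')+1. \]
The triangle inequality gives $|\alpha-\alpha'|\,|s-s'|\le2r$, which proves \eqref{div} if $\alpha\neq\alpha'$.

Suppose that $\alpha=\alpha'>0$ and that $\alpha|s-s'|-2r>\alpha N$. Then the two axes share a segment of length greater than $\alpha N$, and they traverse it in the same direction. Both $c_L$ and $c_{L'}$ translate by $\alpha N$, so $c_L^{-1}c_{L'}$ fixes an edge of $\T$. This element has height zero, so it is trivial by Proposition \ref{Tree}(1), contrary to assumption. Hence $\alpha|s-s'|\le 2r+\alpha N$, and \eqref{div} holds.
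\end{proof}

{\em From here until the end of Section \ref{s:nib} we fix a polynomial group of positive rank, its model $X$, and a value of $N$ for the system of edge lines.}

Distinct edge lines $L,L'$ are {\em parallel} if $c_L=c_{L'}$, and {\em divergent} otherwise. For a divergent pair, $\rho$ is proper by \eqref{div}. The least integer $\tau$ at which $\rho$ is minimal is the {\em pin} of the pair. Translating the pair by $g$ adds $t(g)$ to its pin.

\begin{corollary}\label{Pins}
Let $L,L'$ be distinct edge lines, and let $D=d(L,L')\geq1$.
\begin{enumerate}
\item If they are parallel, then $D\le d(L(s),L')\le D+N$ and $\rho(s)\asymp D$ for all $s$.
\item If they are divergent with pin $\tau$, then
\[ d(L(s),L'(s'))\asymp D+|s-\tau|+|s'-\tau|. \]
\end{enumerate}
\end{corollary}

\begin{proof}
We have $|s-s'|\le d(L(s),L'(s'))$, so that
\begin{equation}\label{level}
\rho(s),\ \rho(s')\le2\,d(L(s),L'(s')).
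\end{equation}
In case (1), translate a closest pair of points by a power of $c_L$, and then use \eqref{level}. In case (2), \eqref{level} gives $\rho(\tau)\le2D$, and hence the upper bound. By \eqref{div}, $|s-\tau|\lesssim\rho(s)$ for every $s$, and with \eqref{level} this gives the lower bound.
\end{proof}

\section{Straightening a barycentre}\label{s:straight}

Barycentres on adjacent vertex spaces need not agree on their common line. The purpos of this section is to make them do so.

\begin{proposition}\label{Straight}
If $Y_v$ has a barycentre for the action of $G_v$, then it has one, $\beta_v$, such that
\[ d\big(\beta_v(\mu),L_e(\lfloor t(\mu)\rfloor)\big)\lesssim1 \]
for every edge $e$ at $v$ and every $\mu\in\PP(L_e)$.
\end{proposition}

Write $Y=Y_v$. In this section ``line'' means an edge line at $v$, and $c$ ranges over the elements $c_L$ for such lines. Let $\LL_c$ be the set of lines with $c_L=c$, and let $Y_c$ be their union. The proof of the following lemma is Mitra's retraction argument \cite{Mi}.

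\begin{lemma}\label{Retract}
There are uniformly Lipschitz maps $q_c:Y\to Y_c$ such that $d(y,q_c(y))\lesssim d(y,Y_c)+1$ and $q_{gcg^{-1}}(gy)=g\,q_c(y)$ for all $g\in G_v$.
\end{lemma}

\begin{proof}
The elements $c$ fall into finitely many $G_v$-conjugacy classes, so we may fix $c$. Let $Z$ be its centraliser in $G_v$. Two lines of $\LL_c$ in the same $G_v$-orbit are in the same $Z$-orbit, so $Y_c$ is a finite union of $Z$-orbits of points. It suffices to find a $Z$-equivariant Lipschitz map from $G_v$ to a finite union of $Z$-orbits in $G_v$. Indeed such a map can be transported to a map $Y\to Y_c$, and by equivariance this moves the points of $Y_c$ a bounded distance.

Write $G_v=F_v\rtimes\langle g_0\rangle$, let $m>0$ generate the image of $Z$ in $G_v/F_v\cong\Z$, and put $A=Z\{1,g_0,\dots,g_0^{m-1}\}$. Right multiplication by a basis of $F_v$ makes each coset $F_vg_0^k$ into a tree $T_k$. The set $A_k=A\cap T_k$ is an orbit of $Z\cap F_v$. This subgroup is the fixed subgroup of an automorphism of $F_v$, so it is finitely generated \cite{Ge1}. Up to the action of $Z$ there are only $m$ values of $k$. Hence the $A_k$ are uniformly quasiconvex, and $A_kg_0$ is at uniformly bounded Hausdorff distance from $A_{k+1}$ in $T_{k+1}$.

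Send each point of $T_k$ to a nearest point of $A_k$, making the choices $Z$-equivariantly. In trees, such projections are coarsely Lipschitz and commute with quasi-isometries up to bounded error. Right multiplication by $g_0$ is a uniform quasi-isometry $T_k\to T_{k+1}$, so the resulting map $G_v\to A$ is Lipschitz.
\end{proof}

\begin{proof}[Proof (Proposition \ref{Straight})]
Consider the $1$-Lipschitz functions on $\PP(Y)$
\[ R(\mu)=\inf_{y\in Y}\norm{\mu-y},\qquad r_c(\mu)=\inf_{L\in\LL_c}\int d(y,L)\,d\mu(y). \]
If $L,L'$ are divergent with pin $\tau$, then Corollary \ref{Pins}(2) gives $d(y,L(\tau))\lesssim d(y,L)+d(y,L')$ for all $y$. So there is $B\ge1$ such that
\begin{equation}\label{unique}
R\le B(r_c+r_{c'})\qquad\text{whenever }c\ne c'.
\end{equation}

Let $L^y\in\LL_c$ be the line containing $q_c(y)$, and let $\Theta_c\mu$ be the image of $\mu$ under $y\mapsto L^y(\lfloor t(\mu)\rfloor)$. By Lemma \ref{Retract} and Corollary \ref{Pins}(1), the maps $y\mapsto L^y(k)$, for $k\in\Z$, are uniformly Lipschitz. Hence $\Theta_c$ is uniformly coarsely Lipschitz. Since $\int|t(y)-t(\mu)|\,d\mu\le2R(\mu)$, we have
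\begin{equation}\label{move}
\norm{\Theta_c\mu-\mu}\lesssim R(\mu)+r_c(\mu)+1.
\end{equation}
Moreover, if $\mu$ is supported on $L\in\LL_c$, then $\Theta_c\mu$ is uniformly close to $L(\lfloor t(\mu)\rfloor)$.

Put $\omega_c=\max\{0,\,1-2B(r_c+1)/R\}$, with $\omega_c=0$ where $R=0$. By \eqref{unique}, at most one $\omega_c$ is non-zero at any given measure. We may therefore define an equivariant map $\Theta:\PP(Y)\to\PP(Y)$ by
\[ \Theta\mu=\mu+\sum_c\omega_c(\mu)\,(\Theta_c\mu-\mu). \]
It fixes every Dirac mass.

We claim that $\Theta$ is coarsely Lipschitz. As $\PP(Y)$ is convex, it is enough to bound $\norm{\Theta\mu-\Theta\nu}$ when $\norm{\mu-\nu}\le1$. At most two values of $c$ contribute. Consider one of them, with $\omega_c(\mu)>0$, say. Its contribution is
\[ (\omega_c(\mu)-\omega_c(\nu))(\Theta_c\mu-\mu)+\omega_c(\nu)\big((\Theta_c\mu-\Theta_c\nu)-(\mu-\nu)\big). \]
The second term is bounded. We have $R(\mu)>2(r_c(\mu)+1)$, so $R(\nu)\geq R(\mu)/2$ and $|\omega_c(\mu)-\omega_c(\nu)|\lesssim1/R(\mu)$. By \eqref{move}, the first term is bounded as well. This proves the claim.

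Finally, suppose that $\mu$ is supported on $L\in\LL_c$, so that $r_c(\mu)=0$. If $R(\mu)\le2B$, then $\Theta\mu=\mu$. Otherwise $\Theta\mu-\Theta_c\mu=(2B/R(\mu))(\mu-\Theta_c\mu)$. In both cases \eqref{move} shows that $\Theta\mu$ is uniformly close to $\Theta_c\mu$. Thus, if $\beta$ is any barycentre on $Y$, we may take $\beta_v=\beta\circ\Theta$.
\end{proof}

\section{Nibbled projections}\label{s:nib}

In this section we project each point $z\in X$ to each edge line and vertex space, and attach to every projection a number that measures its distance from $z$. These numbers must be Lipschitz in $z$, and must increase along $\T$ at least as fast as the projections move.

Fix $z$ and an edge $e$. Let $e_1,\dots,e_n=e$ be the midpoints on $[\loc z,e]$, in order. We call the lines $L_j=L_{e_j}$ the {\em chain} from $z$ to $e$. Put $d_j=d(z,L_j)$. Since edge lines separate, $d_1\le d_2\le\dots\le d_n$, and $d_j\ge1$ for $j\geq2$. For $1\le j<n$, put $D_j=d(L_j,L_{j+1})$, and call the index $j$ parallel or divergent according to the type of the pair $L_j,L_{j+1}$. In the divergent case let $\tau_j$ be the pin.

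A geodesic from $z$ to $L_{j+1}$ meets $L_j$, and all of its heights are within $d_{j+1}$ of $t(z)$. So Corollary \ref{Pins}(2) provides a uniform integer $K\geq1$ such that
\begin{equation}\label{K}
|\tau_j-t(z)|\le K d_{j+1}\qquad\text{for every divergent }j .
\end{equation}

\begin{definition}[Nibbled heights]
Put $h_1=t(z)$. If $j$ is parallel, put $h_{j+1}=h_j$. If $j$ is divergent, let $h_{j+1}$ be the point nearest to $\tau_j$ in the interval
\[ [\,t(z)-2Kd_j,\ t(z)+2Kd_j\,]. \]
A divergent index $j$ is {\em nibbled} if $h_{j+1}\ne\tau_j$.
\end{definition}

Thus a pin has no effect when $z\in L_j$, and it has its full effect when $z$ is far from $L_j$. Put $a_0=d_1$ and, for $1\le j<n$,
\[ a_j=\begin{cases}D_j&\text{if $j$ is parallel,}\\
d(L_j(h_j),L_{j+1})+|h_{j+1}-h_j|&\text{if $j$ is divergent.}\end{cases} \]
By Corollary \ref{Pins}(1) and \eqref{level},
\begin{equation}\label{a}
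a_0\le d(z,L_1(h_1))\le2a_0,\qquad a_j\asymp d(L_j(h_j),L_{j+1}(h_{j+1})).
\end{equation}
We define
\[ \pi_e(z)=L_n(h_n),\qquad \ell_e(z)=\Big(\sum_{j=0}^{n-1}a_jd_{j+1}\Big)^{1/2}. \]
The plain sum of the $a_j$ would not serve. When $z$ moves, each nibbled index may change that sum by a definite amount, and there may be many such indices. The weights $d_{j+1}$ make these changes summable.

\begin{lemma}\label{Sums}
\ \par
\begin{enumerate}
\item The sum of $d_{j+1}$ over the nibbled indices $j$ is at most $2d_n$.
\item $a_0+\dots+a_{n-1}\asymp d_n$.
\item $\ell_e(z)\asymp d_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $j$ is nibbled, then $2Kd_j<|\tau_j-t(z)|$, so $d_{j+1}>2d_j$ by \eqref{K}. This proves (1).

In (2), the lower bound follows from \eqref{a}. For the upper bound, take a geodesic from $z$ to $L_n$ of length $d_n$, and let $L_j(s_j)$ be the point at which it first meets $L_j$. These points cut it into pieces of lengths $g_0,\dots,g_{n-1}$. We have $a_0\le g_0$ and $D_j\le g_j$. If $j$ is divergent, Corollary \ref{Pins}(2) gives
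\[ |s_j-\tau_j|+|s_{j+1}-\tau_j|\lesssim g_j,\qquad a_j\lesssim D_j+|h_j-\tau_j|+|h_{j+1}-\tau_j|. \]
The term $|h_{j+1}-\tau_j|$ vanishes unless $j$ is nibbled, and it is at most $Kd_{j+1}$. By (1), these terms have sum $\lesssim d_n$.

It remains to sum the terms $|h_j-\tau_j|$. For the first divergent index, $h_j=t(z)$ and \eqref{K} applies. Otherwise let $i$ be the preceding divergent index. Then $h_j=h_{i+1}$, so $|h_j-\tau_j|\le|h_{i+1}-\tau_i|+|\tau_i-\tau_j|$. The first summand has already been accounted for, and
\[ |\tau_i-\tau_j|\le|\tau_i-s_{i+1}|+|s_{i+1}-s_j|+|s_j-\tau_j|\lesssim g_i+\dots+g_j . \]
Each $g_k$ occurs in at most two of these estimates, so (2) follows.

For (3), put $A_j=a_0+\dots+a_{j-1}$. Applying (2) to $e_j$ gives $A_j\asymp d_j$. Hence $\ell_e(z)^2\asymp\sum a_jA_{j+1}$, and this sum lies between $A_n^2/2$ and $A_n^2$.
\end{proof}

\begin{lemma}\label{Lip}
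The maps $\pi_e$ and $\ell_e$ are Lipschitz, uniformly in $e$.
\end{lemma}

\begin{proof}
Let $z,z'$ be adjacent, and mark the data for $z'$ with primes.

Suppose first that they have the same chain. Then $|d_j-d_j'|\le1$ and $|h_j-h_j'|\le2K+1$ for all $j$. So $d(\pi_ez,\pi_ez')\lesssim1$ and $|a_j-a_j'|\lesssim1$. We have
\begin{equation}\label{diff}
|\ell_e(z)^2-\ell_e(z')^2|\le\sum_j a_j+\sum_j|a_j-a_j'|\,d_{j+1}' ,
\end{equation}
and the first sum is $\lesssim d_n$ by Lemma \ref{Sums}(2).

If $j$ is parallel, then $a_j=a_j'$. The same holds if $j$ is divergent, has a preceding divergent index $i$, and neither $i$ nor $j$ is nibbled for $z$ or $z'$, because then $h_j=h_j'=\tau_i$ and $h_{j+1}=h_{j+1}'=\tau_j$. So the only indices that contribute to the second sum are
\begin{enumerate}
\item[(i)] $j=0$ and the first divergent index;
\item[(ii)] the indices that are nibbled for $z$ or for $z'$; and
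\item[(iii)] the next divergent index after each of those in (ii).
\end{enumerate}
Those in (i) contribute $\lesssim d_n'$. Since $d_{j+1}\asymp d'_{j+1}$ for $j\geq1$, Lemma \ref{Sums}(1) shows that those in (ii) contribute $\lesssim d_n+d_n'$. Now let $j$ be the next divergent index after an index $i$ that is nibbled for $z$. If $k$ is the next index after $i$ that is nibbled for $z$, then $d_{j+1}\le d_{k+1}$. Distinct $i$ give distinct $k$, and there is at most one $i$ for which $k$ does not exist. The same applies to $z'$. So the indices in (iii) also contribute $\lesssim d_n+d_n'$.

Thus \eqref{diff} is $\lesssim d_n+d'_n\asymp\ell_e(z)+\ell_e(z')$, and so $|\ell_e(z)-\ell_e(z')|\lesssim1$.

If the chains differ, then one of the points, say $z$, lies on an edge line $L$, and its chain consists of $L$ followed by the chain of $z'$. Since $d(z,L)=0$, the first term in $\ell_e(z)^2$ vanishes, and the height assigned to the line after $L$ is $t(z)$. Therefore, if we compute the data for $z$ using the chain of $z'$, the only effect is to change the first remaining coefficient $a_j$ by at most $N$ (Corollary \ref{Pins}(1)). This does not affect the preceding estimates.
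\end{proof}

We extend the definitions to all points of $\T$. For a vertex $v$, put $\pi_v(z)=z$ and $\ell_v(z)=0$ if $z\in Y_v$. Otherwise put $\pi_v(z)=\pi_e(z)$ and $\ell_v(z)=\ell_e(z)$, where $e$ is the edge at $v$ that points towards $\loc z$. These two rules agree on $L_e$. For $p$ on a half-edge $[v,e]$, define $\pi_p(z)\in\PP(Y_v)$ and $\ell_p(z)\geq0$ by affine interpolation between the values at $v$ and at $e$.

\begin{proposition}\label{Proj}
The maps $\pi_p$ and $\ell_p$ form an equivariant family with the following properties.
\begin{enumerate}
\item They are Lipschitz on $X$, uniformly in $p$.
\item If $p,p'$ lie on a common half-edge and $p\in[\loc z,p']$, then
\[ \norm{\pi_{p'}(z)-\pi_p(z)}\lesssim\ell_{p'}(z)-\ell_p(z). \]
In particular, $\ell_p(z)$ does not decrease as $p$ moves away from $\loc z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Equivariance is clear, and (1) follows from Lemma \ref{Lip}. It suffices to prove (2) for the two ends of a half-edge $[v,e]$. If $e\in[\loc z,v]$, both sides vanish. If $\loc z=v$, then $\ell_e(z)-\ell_v(z)=d_1$ and \eqref{a} applies. In the remaining case $\pi_v(z)=\pi_f(z)$ and $\ell_v(z)=\ell_f(z)$, where $f=e_{n-1}$. By Lemma \ref{Sums}(3) and \eqref{a},
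\[ \ell_e(z)-\ell_f(z)=\frac{a_{n-1}d_n}{\ell_e(z)+\ell_f(z)}\asymp a_{n-1}\asymp d(\pi_fz,\pi_ez).\qedhere \]
\end{proof}

\section{Proof of the Bicombing Theorem}\label{s:proof}

We can now assemble the barycentre. Given $\mu\in\PP(X)$, we find a point of $\T$ at which $\mu$ balances, project $\mu$ to the vertex space there, and take the barycentre in that space.

A {\em direction} at $p\in\T$ is a component $\xi$ of $\T\smallsetminus\{p\}$. Define
\[ m_{p,\xi}(z)=\begin{cases}\ell_p(z)&\text{if }\loc z\in\xi,\\-\ell_p(z)&\text{otherwise,}\end{cases}
\qquad m_{p,\xi}(\mu)=\int m_{p,\xi}\,d\mu . \]
These functions are uniformly Lipschitz on $X$. Indeed, suppose that adjacent points fall under different cases. Then $p$ lies on the half-edge between their locations, and $\ell_p$ vanishes at whichever of the two lies on an edge line. So Proposition \ref{Proj}(1) applies in this situation too.

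We call $p$ a {\em centre} for $\mu$ if $m_{p,\xi}(\mu)\le0$ for every direction $\xi$ at $p$.

\begin{lemma}\label{Centre}
Every $\mu\in\PP(X)$ has a centre.
\end{lemma}

\begin{proof}
The locations of the support of $\mu$ span a finite subtree. Start at one of its nodes. If this is not a centre, move in a direction for which $m_{p,\xi}(\mu)>0$; such a direction leads into the subtree. In the interior of a half-edge the values for the two directions are continuous and are negatives of each other. If they reach zero, we have found a centre. If not, we arrive at a node where the value in the backward direction is at most zero, and we repeat. We never turn back, so the process stops.
\end{proof}

\begin{lemma}\label{Variation}
Let $p\neq q$ be centres for $\mu$ and $\nu$ respectively. Let $p=p_0,p_1,\dots,p_k=q$ be the subdivision of $[p,q]$ at the nodes in its interior. Then
\[ \sum_{i<k}\norm{\pi_{p_{i+1}}(\mu)-\pi_{p_i}(\mu)}\lesssim\norm{\mu-\nu}\qquad\text{and}\qquad k\lesssim\norm{\mu-\nu}+1 . \]
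\end{lemma}

\begin{proof}
Let $\xi$ be the direction at $p$ containing $q$, and $\eta$ the direction at $q$ containing $p$. Given $z$, let $r$ be the point of $[p,q]$ nearest to $\loc z$. By Proposition \ref{Proj}(2),
\[ \sum_{i<k}\norm{\pi_{p_{i+1}}(z)-\pi_{p_i}(z)}\lesssim\ell_p(z)+\ell_q(z)-2\ell_r(z)\le m_{p,\xi}(z)+m_{q,\eta}(z). \]
The last step is an equality if $r=p$ or $r=q$, and otherwise its right side is $\ell_p(z)+\ell_q(z)$. Now integrate with respect to $\mu$. We have $m_{p,\xi}(\mu)\le0$ and
\[ m_{q,\eta}(\mu)\le m_{q,\eta}(\mu)-m_{q,\eta}(\nu)\lesssim\norm{\mu-\nu}, \]
which proves the first estimate. Measures on distinct edge lines are at distance at least $1$. So each passage from one midpoint to the next contributes at least $1$ to the sum, and the second estimate follows.
\end{proof}

\begin{proof}[Proof (Theorem \ref{Bary})]
We induct on the rank. In rank zero the group is $\Z$, and we take the integer part of the mean. In positive rank, induction and Proposition \ref{Straight} give barycentres $\beta_v$ on the spaces $Y_v$. We choose them for orbit representatives and translate them, so their constants are uniform. If $e$ joins $v$ to $v'$, then $\beta_v$ and $\beta_{v'}$ are uniformly close on $\PP(L_e)$.

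Given $\mu\in\PP(X)$, choose a centre $p$ and a vertex $v$ with $d(p,v)\le\frac12$, and put
\[ \beta(\mu)=\beta_v(\pi_p(\mu)). \]
Since $G$ is torsion-free and acts freely on $X$, it acts freely on $\PP(X)$. So the choices can be made equivariantly.

The following estimate holds for all possible choices. Let $q,w$ be the choices for a second measure $\nu$, and follow the measures $\pi_{p_i}(\mu)$ from $p$ to $q$. Each segment $[p_i,p_{i+1}]$ lies in a half-edge, and across it we use the barycentre at the vertex of that half-edge. We change from one vertex to another only at midpoints, where the measure is supported on an edge line, so each change has bounded cost. By Lemma \ref{Variation}, or trivially if $p=q$,
\[ d\big(\beta_v(\pi_p\mu),\beta_w(\pi_q\mu)\big)\lesssim\norm{\mu-\nu}+1. \]
By Proposition \ref{Proj}(1),
\[ d\big(\beta_w(\pi_q\mu),\beta_w(\pi_q\nu)\big)\lesssim\norm{\mu-\nu}+1. \]
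Hence $\beta$ is coarsely Lipschitz.

Finally, $p=\loc z$ is a centre for the Dirac mass at $z$, and $\pi_p(z)=z$. Taking $\mu=\nu=z$ above, we see that $\beta(z)$ is uniformly close to $z$.
\end{proof}

\begin{proof}[Proof (Bicombing Theorem)]
The peripheral subgroups in Theorem \ref{RH} are polynomial groups. They have Lipschitz bicombings by Theorem \ref{Bary} and Lemma \ref{BaryComb}, so $G=F\rtimes_\phi\Z$ has one by Proposition \ref{RHcomb}.

For $g\neq1$, of word length $|g|$, consider the points $\sigma(1,g,\min\{1,k/|g|\})$ for $k=0,1,2,\dots$. Consecutive points are a bounded distance apart. Join them by edge paths, allotting the same time to each and pausing where necessary. This gives a path from $1$ to $g$ that is completed in time $\lesssim|g|$. Multiplying $g$ by a generator on each side changes $|g|$ by at most $2$, and hence changes the parameter by $\lesssim 1/|g|$. The defining inequality for $\sigma$ now gives the synchronous fellow-traveller property on both sides.
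\end{proof}

\section{Consequences of the main theorem}

We close with two applications. The first assertion below is the theorem of \cite{BG}, of which we obtain another proof.

\begin{corollary}
The group $F\rtimes_\phi\Z$ satisfies a quadratic isoperimetric inequality, and all of its asymptotic cones are contractible.
\end{corollary}

\begin{proof}
Join one vertex of a loop of length $n$ to all the others by combing paths. This divides the loop into $O(n^2)$ loops of bounded length. In an asymptotic cone the additive constant in the inequality for $\sigma$ disappears. So $\sigma$ induces a continuous map on the cone, and $(y,u)\mapsto\sigma(x,y,u)$ contracts the cone to any chosen point $x$.
\end{proof}

The second application removes the hypothesis that the kernel has finite rank. It uses a theorem of Linton \cite[Theorem 1.1]{Li}: a finitely generated non-free subgroup of the mapping torus of an injective endomorphism of any free group is hyperbolic relative to finitely many subgroups, each isomorphic to the mapping torus of an injective endomorphism of a finitely generated free group.

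\begin{corollary}
Let $G$ be a finitely generated group admitting a homomorphism $t:G\to\Z$ whose kernel is free, of any rank. Then $G$ has a Lipschitz bicombing.
\end{corollary}

\begin{proof}
This is clear if $G$ is free. Otherwise let $P$ be one of Linton's peripheral subgroups. It has a finite $2$-dimensional classifying space, and $\chi(P)=0$. If $t$ vanishes on $P$, then $P$ is free, and so $P\cong\Z$. If not, $P=F'\rtimes\Z$ with $F'$ free. Then $H_1(F';\mathbb Q)$ is a finitely generated $\mathbb Q[\Z]$-module of rank $-\chi(P)=0$. It is therefore finite-dimensional over $\mathbb Q$, so $F'$ has finite rank. In both cases $P$ has a Lipschitz bicombing, and Proposition \ref{RHcomb} completes the proof.
\end{proof}

\end{document}
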